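\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.5cm,vmargin=3.5cm]{geometry}
\usepackage{parskip}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{qtn}[prop]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\dSS}{\dot{SS}}
\newcommand{\muhom}{\mu hom}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Hom}{Hom}
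\DeclareMathOperator{\FillRad}{FillRad}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Orderability of universally tight three-manifolds]{Orderability of universally tight contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every universally tight contact structure on a closed three-manifold, other than the sphere and the connected sums of copies of $S^1\times S^2,$ is orderable in the sense of Eliashberg and Polterovich. No assumption is made on fillings or on Reeb dynamics. If the manifold has an aspherical summand and is not Seifert fibered, we show that it has no positive loop of contactomorphisms at all. The main step is an energy-capacity inequality, valid in all dimensions, which bounds the contact Hofer length of a positive loop from below by the filling radius of a family of Legendrian unknots.
\end{abstract}

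\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Contact isotopies with non-negative Hamiltonian define a bi-invariant relation on the universal cover of the contactomorphism group. Eliashberg and Polterovich \cite{EP} raised the problem of deciding for which closed contact manifolds this relation is a partial order. Such manifolds are called {\em orderable}. They include real projective spaces \cite{Givental,EP}, lens spaces \cite{Milin,Sandon,GKPS}, cosphere bundles \cite{EKP,CN}, hypertight manifolds \cite{AFM}, boundaries of Liouville domains with non-zero symplectic cohomology \cite{AM,CCD}, and certain finite quotients of fillable manifolds \cite{CKZ}. On the other hand, the standard $S^3$ \cite{EKP}, the standard $S^1\times S^2$ \cite{HS} and one of the overtwisted three-spheres \cite{HedickeOT} are not orderable.

Each of the positive results above needs a special contact form, a filling or an explicit model. As far as we know, the problem has therefore remained open in dimension three even for {\em universally tight} contact structures, those whose lift to the universal cover is tight. In this paper we prove that these are orderable as soon as the fundamental group is not free. The examples of $S^3$ and $S^1\times S^2$ show that some such restriction is necessary.

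Our approach comes from Shelukhin's paper \cite{Shelukhin}, where a contact isotopy is measured by the $L^\infty$-norm of its Hamiltonian with respect to a fixed contact form. This measurement ignores the conformal factor, does not change on passing to a cover, and does not increase under cutoffs. It can thus be compared with capacities of subsets of the universal cover, and these may be unbounded. This is done in \cite{Shelukhin} for a prequantization of the two-torus, using explicit symplectic embeddings. For a general universally tight manifold we know the contact structure of the universal cover, but almost nothing about the lifted contact form. We therefore prove an energy-capacity inequality in which the capacity is a purely metric quantity, Gromov's filling radius \cite{Gromov}. This handles aspherical summands. Spherical summands are handled by a second idea from \cite{Shelukhin}: an isotopy supported in a Darboux ball has conjugates of arbitrarily small Hofer norm.

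\subsection{Main results}

All contact manifolds are connected, co-oriented and of dimension $2n+1\geq 3,$ and contactomorphisms preserve the co-orientation. Given a contact form $\al,$ we denote by $X_H$ the contact vector field with $\al(X_H)=H,$ and by $\phi^t_R$ the Reeb flow. The {\em Hofer length} \cite{Shelukhin} of an isotopy $\{\phi_t\}_{t\in[0,1]}$ with Hamiltonian $H$ is
\[ l_\al(\{\phi_t\})=\int_0^1 \sup |H_t|\,dt.\]
The isotopy is {\em positive} if $H>0,$ and is a {\em loop} if $\phi_0=\phi_1=1.$ On open manifolds we impose no condition on supports, so the length may be infinite.

For closed $(M,\xi)$ put $\G=\Cont_0(M,\xi).$ The infimum of the lengths of representing paths defines the contact Hofer norm $|\cdot|_\al$ on $\G,$ and a pseudo-norm on its universal cover $\til\G.$ We write $\til\phi\preceq\til\psi$ if $\til\psi\til\phi^{-1}$ is generated by a non-negative Hamiltonian. By \cite{EP}, this is a partial order if and only if $\G$ contains no contractible positive loop. Our main result is the following.

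\begin{thm}\label{Theorem: orderable}
Let $(M,\xi)$ be a closed universally tight contact three-manifold. If $M$ is not diffeomorphic to $S^3$ or to a connected sum of copies of $S^1\times S^2,$ then $(M,\xi)$ is orderable.
\end{thm}

\begin{rmk}
The excluded manifolds $\#_k(S^1\times S^2),$ $k\geq0,$ are exactly those with free fundamental group, and each has a unique tight contact structure. It is non-orderable for $k=0,1$ \cite{EKP,HS}, and Hedicke and Shelukhin expect the same for all $k$ \cite[Remark 1.6]{HS}. We do not treat these manifolds here.
\end{rmk}

\begin{rmk}
For a simple example, take the connected sum of two three-tori with tight contact structures of positive Giroux torsion. It is universally tight \cite{Colin}. Every Reeb flow on it has a contractible closed orbit \cite{Hofer}, and it has no strong filling \cite{Gay}, so the criteria listed in the introduction do not apply to it.
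\end{rmk}

In the presence of an aspherical summand we also control non-contractible loops. We write $\R^{2n+1}$ for the standard contact space, with coordinates $(u,y,z)\in\R^n\times\R^n\times\R$ and contact structure $\ker(dz-y\,du).$

\begin{thm}\label{Theorem: loops}
Let $(M,\xi)$ be a closed contact manifold satisfying one of the following conditions.
\begin{enumerate}[label=(\roman*)]
\item\label{item: standard cover} Its universal cover is contactomorphic to $\R^{2n+1}.$
\item\label{item: summand} It is a universally tight three-manifold with an aspherical prime summand.
\end{enumerate}
Then the orbits of every positive loop in $\G$ have infinite order in $\pi_1(M).$
\end{thm}

The class of an orbit of a loop of diffeomorphisms is central. A non-trivial free product has trivial center, and a closed orientable irreducible three-manifold whose fundamental group has a central element of infinite order is Seifert fibered \cite{CJ,Gabai}. This gives the following.

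\begin{cor}\label{Corollary: no loops}
A closed universally tight three-manifold that has an aspherical summand and is not Seifert fibered has no positive loop of contactomorphisms. In particular this holds for every universally tight contact structure on a closed hyperbolic three-manifold.
\end{cor}

\begin{rmk}
Prequantization spaces of surfaces show that Seifert manifolds must be excluded. By \cite[Theorem 2.2]{HS}, Theorem \ref{Theorem: orderable} implies that $|\til\phi^t_R|_\al=|t|$ in $\til\G$ for all $t$ and all contact forms $\al.$ By \cite{HedickeLorentz}, the same holds in $\G$ for the manifolds of Corollary \ref{Corollary: no loops}.
\end{rmk}

Theorem \ref{Theorem: loops} follows from an inequality whose statement needs two definitions. Let $\Lambda_0\subset\R^{2n+1}$ be the Legendrian unknot with front $z=\pm(1-|u|^2)^{3/2}.$ The group $\R^{n+1}$ acts on $\R^{2n+1}$ by translations in $(u,z).$ Using its unit sphere $S^n,$ put
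\[P=\Lambda_0\times S^n,\qquad p_0:P\to\R^{2n+1},\quad p_0(x,v)=x+v.\]

\begin{df}
A {\em sweep} is a map $\psi\circ p_0,$ where $\psi$ is a contactomorphism of $\R^{2n+1}.$
\end{df}

All homology, cohomology and sheaves have coefficients in $\kk=\Z/2.$ The next definition is a finite-dimensional form of the filling radius of \cite{Gromov}.

\begin{df}
Let $p$ be a continuous map from $P$ to a Riemannian manifold $N.$ Then $\FillRad(p)\in[0,\infty]$ is the supremum of those $r>0$ for which there exist $m$ and a smooth $1$-Lipschitz map $\Phi:N\to(\R^m,\|\cdot\|_\infty)$ such that $(\Phi p)_*[P]$ is non-zero in the homology of the open $r$-neighborhood of $\Phi p(P).$
\end{df}

\begin{prop}\label{Proposition: energy-capacity}
Let $N\subset\R^{2n+1}$ be a connected open set, equipped with any contact form $\al$ for the standard contact structure and any complete Riemannian metric. Assume that there is $A>0$ such that
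\begin{equation}\label{Equation: speed}
|X_H|\leq A\,(|H|+|dH|)
\end{equation}
pointwise, for all functions $H$ on $N.$ Then for every sweep $p$ with image in $N,$ and every positive loop $\{g_t\}$ of contactomorphisms of $N,$
\[\FillRad(p)\leq 25A\cdot l_\al(\{g_t\})+4.\]
\end{prop}

Since $X_H$ depends linearly on the $1$-jet of $H,$ condition \eqref{Equation: speed} holds whenever the form and the metric are lifted from a closed manifold.

\begin{rmk}
Proposition \ref{Proposition: energy-capacity} resembles the bound of Gromov and Lawson \cite{GL} on filling radii in three-manifolds of positive scalar curvature, and we use it in the same way. Lower bounds on the size of positive loops on overtwisted manifolds appear in \cite{CPS}. Our proof relies on the sheaf-theoretic treatment of non-negative isotopies by Guillermou, Kashiwara and Schapira \cite{GKS}.

In outline, a sweep carries a sheaf $F$ whose graded algebra of endomorphisms is $H^*(S^n).$ A positive loop forces the continuation morphism of $F$ along the Reeb flow to vanish, at any time exceeding the Hofer length of the loop. Using this, we turn every cohomology class on a sufficiently large neighborhood of $\Phi p(P)$ into an endomorphism of $F.$ A class that is non-zero on $[P]$ would give a non-zero endomorphism of degree $2n,$ and there is none.
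\end{rmk}

Large filling radii are supplied by the following lemma, which is essentially due to Gromov \cite{Gromov}.

\begin{lma}\label{Lemma: large}
Let $Y$ be a closed aspherical Riemannian manifold, and let $o\in\til Y.$ For every $r$ there is $R$ with the following property. If $p:P\to\til Y$ avoids the closed $R$-ball around $o,$ and $p_*[P]\neq0$ in $H_{2n}(\til Y\setminus\{o\}),$ then $\FillRad(p)\geq r.$
\end{lma}

In dimension three, the required embeddings of covers come from Eliashberg's uniqueness theorems. By a {\em chart} we mean an open set contactomorphic to $\R^{2n+1}.$

\begin{lma}\label{Lemma: covers}
Let $(M,\xi)$ be a closed universally tight three-manifold, and let $Y$ be a prime summand of $M.$ There are a universally tight contact structure on $Y$ and a closed ball $D\subset Y,$ contained in a chart, such that $Y^\circ=Y\setminus \mathrm{int}\,D$ is a contact submanifold of $M$ and the following holds. Let $\wh Y$ and $\wh M$ be the covers given by a subgroup of $\pi_1(Y)\subset\pi_1(M),$ and let $\wh Y^\circ\subset\wh Y$ be the preimage of $Y^\circ.$ Then $\wh M$ has a contact embedding into $\wh Y$ which is the identity on $\wh Y^\circ.$
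\end{lma}

Finally, spherical summands are reduced to lens spaces by the next statement.

\begin{prop}\label{Proposition: downscaling}
Let $Y$ be a closed contact manifold, and let $U\subset Y$ be a union of finitely many disjoint charts. Assume that there is a contractible loop $\{g_t\}$ of contactomorphisms of $Y$ such that $t\mapsto g_t(x)$ is positively transverse to the contact structure for all $x\notin U.$ Then $Y$ is not orderable.
\end{prop}

\begin{rmk}
In the terminology of \cite{Uljarevic}, the assumption says that $Y\setminus U$ is immaterial. The proof combines the downscaling argument of \cite{Shelukhin} with the principle of \cite{HS} that a shortening of the Reeb flow implies non-orderability.
\end{rmk}

Our method says nothing when the universal cover is overtwisted, which leaves the following question.

\begin{qtn}
Is every closed tight contact three-manifold with non-free fundamental group orderable?
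\end{qtn}

\section{Proofs}

We begin with the facts about sheaves that we need. A {\em sheaf} is a locally bounded complex of sheaves of $\kk$-vector spaces, regarded in the derived category. We write $SS(E)$ for the microsupport, and a dot indicates removal of the zero section. For a locally closed set $S,$ the sheaf $E_S$ is $E\otimes\kk_S.$ We use freely the bounds of \cite[Section 5.4]{KS} for the microsupport of proper direct images and of non-characteristic restrictions and tensor products. We also use that a sheaf whose microsupport annihilates the fibers of a submersion is locally a pullback from the base. In addition we require the following.

\begin{enumerate}[label=(S\arabic*)]
\item\label{item: half space} Let $E$ be a sheaf on $V\times J,$ with $J$ an open interval, and let $\pi$ be the projection to $V.$ If the $T^*J$-component of $SS(E)$ is non-positive, then for $[a,b]\subset J$ the restriction $R\pi_*(E_{V\times[a,b]})\to E|_{V\times\{a\}}$ is an isomorphism. If it is non-negative, the restriction to $V\times\{b\}$ is an isomorphism. See \cite[Section 5.2]{KS} and \cite[Section 4]{GKS}.

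\item\label{item: muhom} For sheaves $E,E'$ on $V,$ the sheaf $\muhom(E,E')$ on $T^*V$ is supported in $SS(E)\cap SS(E'),$ and its direct image to $V$ is $R\mathcal{H}om(E,E').$ Thus a morphism $c:E\to E'[j]$ defines a class $\mu(c)$ in $H^j$ of $\muhom(E,E')$ over any subset of $T^*V.$ This assignment is $H^*(V)$-linear and commutes with restriction to open subsets of $V.$ The class $\mu(\mathrm{id}_E)$ is non-zero at each point of $SS(E).$ See \cite[Sections 4.4, 5.4, 6.1]{KS}.

\item\label{item: direct image} Let $\pi:V\times T\to V$ be the projection, $E$ a sheaf on $V,$ and $E'$ a compactly supported sheaf on $V\times T.$ Then $\muhom(\pi^{-1}E,E')$ is supported on $T^*V\times T,$ and its direct image to $T^*V$ is isomorphic to $\muhom(E,R\pi_*E'),$ naturally in $E'.$ See \cite[Section 4.4]{KS}.
\end{enumerate}

Until the end of the proof of Proposition \ref{Proposition: energy-capacity} we work in its setting. Transporting all data by a contactomorphism of $\R^{2n+1},$ we assume that $p=p_0.$ We identify the symplectization of $\R^{2n+1}$ with the set of covectors $\zeta(dz-y\,du),$ $\zeta>0,$ in $T^*\R^{n+1}.$

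Let $Z\subset\R^{n+1}$ be the region bounded by the front of $\Lambda_0,$ with only its lower side included:
\[Z=\{(u,z):\ |u|<1,\ -(1-|u|^2)^{3/2}\leq z<(1-|u|^2)^{3/2}\}.\]
Then $\dSS(\kk_Z)$ is the cone over $\Lambda_0,$ and $\kk_Z$ is simple along it (see \cite[Example 5.3.4 and Section 7.5]{KS}). Put
\[W=\R^{n+1}\times S^n,\qquad \cZ=\{(e+v,v):\ e\in Z,\ v\in S^n\},\qquad F=\kk_{\cZ},\qquad\Lambda=\dSS(F).\]
A diffeomorphism of $W$ takes $\cZ$ to $Z\times S^n.$ Hence $\Lambda\cong P\times\R_{>0},$ and
\begin{equation}\label{Equation: simple}
\muhom(F,F)|_{\dot T^*W}\cong\kk_\Lambda.
\end{equation}
We write points of $\Lambda$ as $(\eta,\beta),$ where $\beta\in T^*S^n,$ and $\eta\in\dot T^*\R^{n+1}$ lies over the corresponding point of $p(P).$ Let $B\subset\cZ$ be the copy of $S^n$ given by the lowest point $e=(0,-1)$ of $Z.$

\begin{lma}\label{Lemma: unknot}
Let $E$ be a compactly supported sheaf on $W$ with $\dSS(E)\subset\Lambda.$ Then $E$ is locally constant on $\cZ$ and has zero stalks elsewhere. Restriction to $B$ gives $\Hom(F,E[j])\cong H^j(B;E|_B).$ In particular $\Hom(F,F[2n])=0.$
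\end{lma}

\begin{proof}[Proof of Lemma \ref{Lemma: unknot}]
The sheaf $E$ is locally constant off $\partial\cZ.$ The complement of $\ol\cZ$ is connected and unbounded, so $E$ vanishes there. Lines in the $z$-direction are non-characteristic, and the restriction of $E$ to each has non-negative microsupport. Apply \ref{item: half space} to a segment going upwards from a point of $\ol\cZ\setminus\cZ.$ Since $E$ vanishes on the rest of the segment, it vanishes at this point too.

The lower side of $\cZ$ is a smooth hypersurface $\{z'=0\},$ near which $SS(E)\subset\R_{\geq0}\,dz'.$ So $E$ is locally pulled back from the $z'$-line, where it is locally constant for $z'>0,$ and hence by \ref{item: half space} for $z'\geq0.$ This proves the first claim. Extension by zero from $\cZ$ is fully faithful, so $\Hom(F,E[j])=H^j(\cZ;E|_\cZ).$ Finally, $\cZ$ deformation retracts to $B.$
\end{proof}

Next let $H=H^\tau_t(x)$ be a smooth family of time-dependent Hamiltonians supported in a compact subset of $N,$ with $\tau$ in an open convex subset $T$ of a Euclidean space. Let $\ol H$ be its degree $1$ homogeneous lift, extended by zero to $\dot T^*\R^{n+1},$ and let $\ol\phi{}^t_\tau$ be the flow of $\ol H{}^\tau.$ We compose $F$ with the kernel that \cite[Theorem 3.7, Remark 3.9]{GKS} associates to this family of flows, and restrict to $t=1.$ The result is a sheaf $F^H$ on $W\times T$ with support proper over $T.$ The construction commutes with smooth changes of parameter, $F^0$ is the pullback of $F,$ and every element of $\dSS(F^H)$ over $\tau$ has the form
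\begin{equation}\label{Equation: microsupport}
\Big(\ol\phi{}^1_\tau(\eta),\ \beta,\ -\int_0^1 (d_\tau\ol H_t)(\ol\phi{}^t_\tau(\eta))\,dt\Big),\qquad(\eta,\beta)\in\Lambda.
\end{equation}
If $x(t)$ is the underlying trajectory in $N,$ then the integrand is a positive multiple of $d_\tau H_t(x(t)).$ This is the only place where conformal factors enter, and their size will not matter.

Assume that $H\leq H'$ for $\tau$ in an open set $T_0\subset T.$ Apply the construction to $(1-s)H+sH',$ with $s$ as an additional parameter. By \eqref{Equation: microsupport}, the $s$-component of the microsupport is non-positive over $T_0.$ So by \ref{item: half space} the direct image along $0\leq s\leq1$ is identified with the restriction to $s=0.$ Restricting it to $s=1$ defines the {\em continuation morphism} $c(H,H'):F^H\to F^{H'}$ on $W\times T_0.$ It has the following standard properties.

\begin{lma}\label{Lemma: continuation}
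\leavevmode
\begin{enumerate}[label=(C\arabic*)]
\item\label{item: composition} If $H\leq H'\leq H''$ over $T_0,$ then $c(H,H'')=c(H',H'')\circ c(H,H').$
\item\label{item: cutoff} If $H\leq H',$ and $H=H'$ near the trajectories of $H$ that start on $p(P),$ then $c(H,H')$ is an isomorphism.
\end{enumerate}
\end{lma}

\begin{proof}[Proof of Lemma \ref{Lemma: continuation}]
For \ref{item: composition} use the family $H+s(H'-H)+s'(H''-H').$ Applying \ref{item: half space} twice, we identify the direct image along the square $[0,1]^2$ with the restriction to $(0,0).$ Both sides of the equality are then the restriction to $(1,1).$ In \ref{item: cutoff} the $s$-component in \eqref{Equation: microsupport} is zero, so \ref{item: half space} applies at both endpoints.
\end{proof}

The next lemma is where the Hofer length is used.

\begin{lma}\label{Lemma: vanishing}
Let $\{g_t\}$ be a positive loop on $N,$ and let $C>l_\al(\{g_t\}).$ Let $\chi_1:N\to[0,1]$ be compactly supported and equal to $1$ near $\bigcup_{0\leq t\leq C}\phi^t_R(p(P)).$ Then $c(0,C\chi_1)=0.$
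\end{lma}

\begin{proof}[Proof of Lemma \ref{Lemma: vanishing}]
Choose a compactly supported $\chi_2:N\to[0,1]$ equal to $1$ near $\supp\chi_1$ and near $\bigcup_t g_t(p(P)).$ After reparametrizing time, the Hamiltonian $G$ of the loop satisfies $G\leq C$ on $\supp\chi_2.$ Let $H_0=\al(\partial_z)>0.$ For small $\delta>0$ we have
\[0\leq\delta\chi_2H_0\leq\chi_2G\leq C\chi_2.\]

Near $p(P)$ the time-one map of $\delta\chi_2H_0$ is the translation by $\delta$ in the $z$-direction. By Lemma \ref{Lemma: unknot}, the stalks of $F^{\delta\chi_2H_0}$ vanish outside the corresponding translate of $\cZ,$ and in particular along $B.$ By \ref{item: composition}, the restriction of $c(0,\chi_2G)$ to $B$ is therefore zero.

The time-one map of $\chi_2G$ is the identity near $p(P).$ So Lemma \ref{Lemma: unknot} applies to $F^{\chi_2G},$ and gives $c(0,\chi_2G)=0.$ By \ref{item: composition} we get $c(0,C\chi_2)=0.$ This morphism is the composition of $c(0,C\chi_1)$ with $c(C\chi_1,C\chi_2),$ and the latter is an isomorphism by \ref{item: cutoff}.
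\end{proof}

\begin{proof}[Proof of Proposition \ref{Proposition: energy-capacity}]
Suppose that the inequality fails. Then there is $C>l_\al(\{g_t\})$ such that $r:=25AC+4<\FillRad(p).$ Choose a smooth $1$-Lipschitz map $\Phi:N\to(\R^m,\|\cdot\|_\infty)$ and a class
\[a\in H^{2n}(U),\qquad(\Phi p)^*a\neq0,\]
where $U$ is the open $r$-neighborhood of $\Phi p(P).$ We shall reach a contradiction in four steps.

{\em Step 1: a family of Hamiltonians.} Let $\|\cdot\|$ be the $\ell^k$-norm on $\R^m,$ with $k$ even and so large that $\|\cdot\|_\infty\leq\|\cdot\|\leq2\|\cdot\|_\infty.$ It is smooth away from $0.$ Its differential $\nu_w$ at $w\neq0$ has dual norm $1$ and satisfies $\nu_w(w)=\|w\|.$ Hence
\begin{equation}\label{Equation: norm}
\nu_w(w')>0\quad\text{whenever}\quad\|w'-w\|<\|w\|.
\end{equation}
Choose a smooth function $h$ on $\R$ that vanishes for $s\leq0,$ with $0<h'(s)\leq\min(s,1)$ for $s>0$ and $h'(s)=1$ for $s\geq2.$ Then $s-2\leq h(s)\leq s$ for $s\geq0.$ For $q\in\R^m$ and $x\in N$ put
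\[K^q(x)=\frac1{24A}\,h(\|q-\Phi(x)\|).\]
This function is smooth and non-negative, and vanishes to infinite order where $q=\Phi(x).$

Let $x(t)$ be a trajectory of $K^q,$ and put $w(t)=q-\Phi(x(t)).$ By \eqref{Equation: speed},
\[|\dot x|\leq\tfrac1{24}\big(h(\|w\|)+2h'(\|w\|)\big)\leq\tfrac18\|w\|,\qquad\|\dot w\|\leq2|\dot x|\leq\tfrac14\|w\|.\]
In particular the flow is complete. If $w(0)\neq0,$ then $w(t)$ never vanishes, and Gronwall's inequality, applied backwards from time $t,$ gives
\[\|w(0)-w(t)\|\leq(e^{1/2}-1)\|w(t)\|<\|w(t)\|\qquad\text{for }0\leq t\leq2.\]
Since $d_qK(x(t))$ is a positive multiple of $\nu_{w(t)},$ we obtain from \eqref{Equation: norm} that
\begin{equation}\label{Equation: positivity}
\langle d_qK(x(t)),w(0)\rangle>0\qquad\text{for }0\leq t\leq2,\text{ if }w(0)\neq0.
\end{equation}

Let $Q$ be a closed $\|\cdot\|$-ball centered at $0$ that contains $U,$ and let $T$ be a larger open ball. By \eqref{Equation: speed} the Reeb flow has speed at most $A.$ So we can choose $\chi_1$ as in Lemma \ref{Lemma: vanishing} with support in the $(AC+1)$-neighborhood of $p(P).$ Choose a compactly supported $\chi:N\to[0,1]$ which equals $1$ on $\supp\chi_1,$ and near all trajectories $x(t),$ $|t|\leq2,$ with $x(0)\in p(P)$ and $q\in T.$ Let $\pi:W\times T\to W$ be the projection, and put
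\[E=(F^{\chi K})_{W\times Q}.\]
The continuation morphism $c(0,\chi K)$ induces $c_Q:(\pi^{-1}F)_{W\times Q}\to E.$ Let $c:\pi^{-1}F\to E$ be its composition with the restriction morphism $\pi^{-1}F\to(\pi^{-1}F)_{W\times Q}.$

{\em Step 2: the morphism $R\pi_*c_Q:F\to R\pi_*E$ is an isomorphism.} Consider the sheaf
\[E'=(F^{s\chi K})_{W\times Q\times(-2,2)}\quad\text{on}\quad W\times T\times(-2,2).\]
The covectors \eqref{Equation: microsupport} have non-zero $W$-component, so the tensor product defining $E'$ is non-characteristic. Hence every element of $SS(E')$ is the sum of an element of $SS(F^{s\chi K})$ and a covector $-\kappa\nu_q,$ where $\kappa\geq0,$ and $\kappa=0$ unless $q\in\partial Q.$

Take such a sum, over $0<s<2,$ which is non-zero and has zero $q$-component. Its first term is then non-zero, and comes from a point $(\eta,\beta)\in\Lambda$ and a trajectory $x(t),$ $0\leq t\leq s,$ with $x(0)\in p(P).$ Suppose that $w(0)\neq0.$ By \eqref{Equation: microsupport} and \eqref{Equation: positivity}, the $q$-component of the first term is negative on $w(0).$ If $q\in\partial Q,$ then $\|w(0)-q\|=\|\Phi(x(0))\|<\|q\|,$ so $-\kappa\nu_q(w(0))\leq0$ by \eqref{Equation: norm}. The $q$-component of the sum is thus non-zero, a contradiction. Therefore $q=\Phi(x(0)).$ Then $K^q$ vanishes to infinite order at $x(0),$ so the flow fixes $\eta,$ and the $s$-component is zero.

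The same argument for $s=1$ fixed shows that
\begin{equation}\label{Equation: graph}
SS(E)\cap(\dot T^*W\times T)\subset\Sigma,
\end{equation}
where $\Sigma\subset\Lambda\times U$ is the graph of the map $\Lambda\to P\xrightarrow{\Phi p}U.$ In particular $\dSS(R\pi_*E)\subset\Lambda.$ By Lemma \ref{Lemma: unknot} and the connectedness of $\cZ,$ it now suffices to show that $R\pi_*c_Q$ is an isomorphism on the stalk at one interior point $e$ of $\cZ.$

Let $\cE$ be the direct image of $E'$ to $W\times(-2,2).$ Over $0<s<2$ we have shown that $\dSS(\cE)$ lies in the product of $\Lambda$ with the zero section. So $\cE$ is locally constant near $(e,s)$ for these $s.$ It is also locally constant near $(e,0),$ since by \eqref{Equation: microsupport} the sheaf $F^{s\chi K}$ is locally constant near $\{e\}\times Q\times\{0\}.$ Hence both arrows in
\[\cE_{(e,0)}\longleftarrow R\Gamma(\{e\}\times[0,1];\cE)\longrightarrow\cE_{(e,1)}\]
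are isomorphisms. By proper base change, the stalk of $R\pi_*c_Q$ at $e$ is the inverse of the first arrow followed by the second. This completes Step 2. By adjunction and Lemma \ref{Lemma: unknot} we conclude that
\begin{equation}\label{Equation: no morphisms}
\Hom(\pi^{-1}F,E[2n])\cong\Hom(F,F[2n])=0.
\end{equation}

{\em Step 3: $a\cdot c=0$ on $W\times U.$} Let $T_0\subset T$ be the open set of points at $\|\cdot\|_\infty$-distance greater than $r-1$ from $\Phi p(P).$ For $q\in T_0$ and $x\in\supp\chi_1$ we have $\|q-\Phi(x)\|\geq r-AC-2,$ and so
\[K^q(x)\geq\frac{r-AC-4}{24A}=C.\]
Thus $0\leq C\chi_1\leq\chi K$ over $T_0.$ By \ref{item: composition} and Lemma \ref{Lemma: vanishing}, the morphism $c$ vanishes on $W\times T_0,$ and hence on the closed subset $W\times(T\setminus U).$ The distinguished triangle
\[E_{W\times U}\to E\to E_{W\times(T\setminus U)}\xrightarrow{+1}\]
shows that $c$ lifts to a morphism $\pi^{-1}F\to E_{W\times U}.$ The class $a$ acts on the sheaf $E_{W\times U},$ so we may form the composition
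\[\pi^{-1}F\longrightarrow E_{W\times U}\xrightarrow{\ a\ }E_{W\times U}[2n]\longrightarrow E[2n].\]
It is zero by \eqref{Equation: no morphisms}, and its restriction to $W\times U$ is $a\cdot c.$

{\em Step 4: $a\cdot c\neq0$ on $W\times U.$} Let $\cM$ be the restriction of $\muhom(\pi^{-1}F,E)$ to $\dot T^*W\times T.$ By \ref{item: muhom} and \eqref{Equation: graph} it is supported on $\Sigma,$ which projects homeomorphically onto $\Lambda.$ By \ref{item: direct image}, Step 2 and \eqref{Equation: simple}, its direct image to $\dot T^*W$ is $\kk_\Lambda.$ Hence $\cM\cong\kk_\Sigma.$

By \ref{item: direct image} and Step 2, the morphism $c_Q$ induces an isomorphism on the cohomology of $\muhom(\pi^{-1}F,-)$ over $\dot T^*W\times T.$ The class of the restriction morphism $\pi^{-1}F\to(\pi^{-1}F)_{W\times Q}$ in this cohomology is non-zero by \ref{item: muhom}, because this morphism is the identity over the interior of $Q.$ So $\mu(c)$ is the non-zero element of $H^0(\Sigma;\cM)\cong\kk.$ Since $\Sigma$ lies over $W\times U,$ the linearity in \ref{item: muhom} gives
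\[\mu(a\cdot c)=a\cdot\mu(c)=(\Phi p)^*a\neq0\quad\text{in}\quad H^{2n}(\Sigma;\cM)\cong H^{2n}(P).\]
This contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lemma: large}]
Choose a $1$-dense set $x_1,\ldots,x_m$ in $p(P),$ and smooth $1$-Lipschitz functions $\Phi_i$ on $\til Y$ that differ from $d(\cdot,x_i)$ by at most $1/2$ on $p(P).$ Then $\Phi=(\Phi_1,\ldots,\Phi_m)$ satisfies
\[d(x,x')\leq\|\Phi(x)-\Phi(x')\|_\infty+3\qquad\text{for }x,x'\in p(P).\]
Suppose that $(\Phi p)_*[P]$ vanishes in the $r$-neighborhood $U$ of $\Phi p(P).$ Then there are a finite simplicial complex $L\supset P$ of dimension $2n+1$ in which $[P]=0,$ and an extension $f:L\to U$ of $\Phi p.$ Subdivide so that the images of all simplices under $f,$ and of the simplices of $P$ under $p,$ have diameter at most $1.$

Extend $p$ to each vertex $v\notin P$ by choosing a point of $p(P)$ whose image under $\Phi$ is within $r$ of $f(v).$ Adjacent vertices are sent to points at distance at most $2r+4.$ Since $\til Y$ is contractible and $Y$ is compact, every ball in $\til Y$ contracts inside a concentric ball whose radius depends only on that of the first. So we can extend $p$ over $L,$ one skeleton at a time, staying within a distance $R$ of $p(P)$ that depends only on $r,$ $n$ and $Y.$ If $p(P)$ avoids the closed $R$-ball around $o,$ this shows that $p_*[P]=0$ in $\til Y\setminus\{o\}.$
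\end{proof}

Before turning to covers we note a simple consequence of the existence of contact dilations of $\R^{2n+1}.$
\begin{enumerate}[label=(D)]
\item\label{item: push} Let $D$ be a compact subset of a chart $D',$ and let $S$ be a closed set that does not contain $D'.$ Then a contact isotopy with compact support in $D'$ moves $S$ off $D.$
\end{enumerate}
Indeed, a cut-off dilation contracts $D$ into a small neighborhood of a point of $D'\setminus S,$ and we take its inverse. Applying this to an overtwisted disk, we see that filling in boundary spheres of a tight three-manifold by standard balls preserves tightness.

We also use the following results. Every tight contact structure on $\R^3$ is standard \cite{EliashbergR3}. Two tight contact structures on a closed three-ball that agree near the boundary are isotopic relative to a neighborhood of the boundary \cite{EliashbergMartinet}. A sphere in a tight three-manifold has, after a $C^0$-small isotopy, a neighborhood contactomorphic to that of the boundary of a standard ball \cite{Giroux}; we call such a sphere {\em standard}. Finally, by geometrization (see \cite{AFW}), a closed orientable prime three-manifold is $S^1\times S^2,$ a spherical space form, or covered by $\R^3.$ Hence the universal cover of any closed orientable three-manifold is exhausted by {\em punctured spheres}, that is, by complements in $S^3$ of finitely many open balls with disjoint closures.

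\begin{proof}[Proof of Lemma \ref{Lemma: covers}]
Split off $Y^\circ$ from $M$ along a standard sphere, and obtain $Y$ by gluing in a standard ball $D.$ The universal cover of $Y^\circ$ lies in $\til M,$ and so is tight. By \ref{item: push}, $\til Y$ is tight.

The inclusion $\wh Y^\circ\subset\wh M$ is an isomorphism on fundamental groups. By van Kampen's theorem, the closure $V$ of each complementary component is simply connected and is attached along a single sphere $S.$ So $V$ lifts to one side of a sphere in $\til M,$ and is tight. It suffices to embed $V$ into the lift $D_S\subset\wh Y$ of $D$ bounded by $S,$ extending the given identification near $S.$

Exhaust $V$ by punctured spheres $V_1\subset V_2\subset\ldots$ with standard boundary spheres, each containing $S$ and lying in the interior of the next relative to $V.$ Fill in the boundary spheres of $V_1$ other than $S$ by standard balls. The result is a tight ball, which is contactomorphic to $D_S$ relative to a neighborhood of $S.$ This embeds a neighborhood of $V_1$ into $D_S.$

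Assume that a neighborhood of $V_j$ has been embedded. By Alexander's theorem, the complement of the image of $V_j$ in $D_S$ consists of balls, one for each boundary sphere $S'\neq S$ of $V_j.$ The part of $V_{j+1}$ beyond $S'$ is a punctured sphere, and the same argument embeds it into the corresponding ball. The union of the successive embeddings is the required embedding of $V.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: loops}]
Suppose that the orbits of a positive loop have finite order. Then an iterate of it lifts to a positive loop on $N=\til M.$ Equip $N$ with a contact form and a metric lifted from $M.$ The lifted loop has finite Hofer length, and \eqref{Equation: speed} holds. By Proposition \ref{Proposition: energy-capacity}, it suffices to realize $N$ as an open subset of $\R^{2n+1}$ that contains sweeps of arbitrarily large filling radius.

We first show that $p_0$ has odd winding number around the point $o=(0,0,-1).$ Extend $p_0$ by the same formula to all $|v|\leq1.$ If $x+v=o,$ then $y(x)=0,$ so $x$ is the lowest point, the highest point or a cusp point of the front. Accordingly $|v|$ equals $0,$ $2$ or $\sqrt2.$ Thus the extension passes through $o$ exactly once. It does so transversally, since $y=3u+O(|u|^3)$ on $\Lambda_0$ near its lowest point. Composing $p_0$ with the contact dilations
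\[(u,y,z)\mapsto(\la u,\la y,\la^2(z+1)-1),\qquad\la\to\infty,\]
we obtain sweeps that have odd winding number around $o$ and avoid any given compact set. In case \ref{item: standard cover}, Lemma \ref{Lemma: large} with $Y=M$ finishes the proof.

In case \ref{item: summand}, let $Y$ be an aspherical summand. By Lemma \ref{Lemma: covers}, $\til Y$ is the standard $\R^3$ and $\til Y^\circ\subset N\subset\til Y.$ A chart containing $D$ lifts to disjoint charts of uniformly bounded diameter. Using \ref{item: push} in finitely many of them, we push the sweeps above into $\til Y^\circ.$ This moves points by a bounded distance. So the new sweeps still avoid arbitrarily large balls around $o,$ and for large $\la$ they have the same winding number. By Lemma \ref{Lemma: large} their filling radii in $\til Y$ are unbounded.

There is a smooth map $M\to Y$ equal to the identity on $Y^\circ.$ After rescaling the metric of $Y$ it is $1$-Lipschitz. It lifts to a $1$-Lipschitz map $N\to\til Y$ equal to the identity on $\til Y^\circ.$ Composing with this map, we see that the filling radius of each sweep in $N$ is at least its filling radius in $\til Y.$
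\end{proof}

\begin{proof}[Proof of Proposition \ref{Proposition: downscaling}]
Fix a contact form $\al$ on $Y,$ and define $G_t$ by $\partial_tg_t=dg_t(X_{G_t}).$ It is positive on $Y\setminus U,$ and hence outside a compact subset of $U$ independent of $t.$ Choose a function $H\geq0$ with compact support in $U$ such that $G_t+H>0$ everywhere. Let $\{b_t\}$ be the flow of $H,$ and let $\til b\in\til\G$ be its time-one class. The path $\{g_tb_t\}$ has velocity $dg_t(X_{G_t+H})\circ b_t,$ so it is positive. It represents $\til b,$ because $\{g_t\}$ is contractible. Therefore there is $\delta>0$ with $\til\phi^{2\delta}_R\preceq\til b,$ and so
\[\til\phi^{2k\delta}_R\preceq\til b^k\qquad\text{for all }k\geq1.\]

As in \cite{Shelukhin}, cut-off dilations in the charts give $\til\psi\in\til\G$ whose conformal factor is as small as we wish on $\supp H.$ Conjugation by $\til\psi$ multiplies the values of the Hamiltonian by this factor, so we may assume that $|\til\psi\til b\til\psi^{-1}|_\al\leq\delta.$ By symmetry and the triangle inequality,
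\[|\til b^k|_\al\leq2|\til\psi|_\al+k\delta.\]
For large $k$ we can therefore choose $C$ with $|\til b^k|_\al<C<2k\delta.$ After reparametrization, $\til b^k$ is generated by a Hamiltonian bounded above by $C,$ whence $\til b^k\preceq\til\phi^C_R.$ It follows that $1\preceq\til\phi^t_R\preceq1$ for all $0\leq t\leq2k\delta-C.$ Thus $\preceq$ is not a partial order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: orderable}]
Suppose that $\G$ contains a contractible positive loop. Its orbits are contractible, so by Theorem \ref{Theorem: loops} no summand of $M$ is aspherical. By our assumption, $M$ then has a summand $Y$ which is a spherical space form with non-trivial fundamental group. Apply Lemma \ref{Lemma: covers} to a subgroup of $\pi_1(Y)$ of prime order. Then $\wh Y$ is a lens space with a universally tight contact structure. Up to co-orientation this is the standard one \cite[Proposition 5.1]{Honda}, and hence $\wh Y$ is orderable \cite{GKPS}. We have $\wh Y^\circ\subset\wh M\subset\wh Y,$ and the complement of $\wh Y^\circ$ in $\wh Y$ lies in a union of finitely many disjoint charts.

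Lift a null-homotopy of the loop to a family $g_{s,t},$ $(s,t)\in[0,1]^2,$ of contactomorphisms of $\wh M.$ Here $g_{0,t}=g_{s,0}=g_{s,1}=1,$ and $\{g_{1,t}\}$ is positive. Choose a compactly supported function on $\wh M$ that equals $1$ near $\bigcup_{s,t}g_{s,t}(\wh Y^\circ).$ For each $t,$ multiply the Hamiltonian of $s\mapsto g_{s,t}$ by this function, extend by zero to $\wh Y,$ and integrate in $s.$ We obtain contactomorphisms $g'_{s,t}$ of $\wh Y$ that agree with $g_{s,t}$ on $\wh Y^\circ,$ and satisfy $g'_{0,t}=g'_{s,0}=g'_{s,1}=1.$

So $\{g'_{1,t}\}$ is a contractible loop that moves every point of $\wh Y^\circ$ positively. By Proposition \ref{Proposition: downscaling}, $\wh Y$ is not orderable. This is a contradiction.
\end{proof}

\end{document}
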